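\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Euclidean structures and dual complexes of log Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\OO}{{\cal O}}
\newcommand{\DD}{{\cal D}}
\newcommand{\MM}{{\cal M}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\epp}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dual complex of every projective log Calabi-Yau pair is PL homeomorphic to the quotient of a sphere by a finite orthogonal group. This answers a question of Koll\'ar and Xu, with no restriction on the dimension, the coefficients or the singularities. The proof uses a random walk defined by the mirror algebra. Its scaling limit is a flat Euclidean structure on the cone over the dual complex. As a consequence, the Kontsevich-Soibelman skeleton of a Calabi-Yau degeneration is a PL orbifold, and it is a closed PL manifold for a maximal Kulikov degeneration.
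\end{abstract}

\section{Introduction}

\subsection{}

A {\it log Calabi-Yau pair} $(X,\Delta)$ consists of a normal complex projective variety and an effective $\Q$-divisor, such that the pair is log canonical and $K_X+\Delta\sim_\Q0$. On a log resolution, the intersections of the divisors of log discrepancy zero are recorded by the {\it dual complex} $D(X,\Delta)$. Up to PL homeomorphism it is a crepant birational invariant [dFKX].

Such complexes occur in Mirror Symmetry as links. Kontsevich and Soibelman attached a skeleton to a degenerating Calabi-Yau manifold, and presented it as a PL manifold ([KoSo], Sections 1.3 and 6.6). The skeleton is the dual complex of the special fiber of a minimal dlt model [NX], and the links of its vertices are dual complexes of log Calabi-Yau pairs. Koll\'ar and Xu asked whether these are always finite quotients of spheres in the PL category ([KX], Question 4). The question is also known as the algebro-geometric Poincar\'e conjecture. We answer it.

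\begin{thm}\label{main}
Let $(X,\Delta)$ be a log Calabi-Yau pair whose dual complex has dimension $d-1\ge0$. Then $D(X,\Delta)$ is PL homeomorphic to $S^{d-1}/G$ for a finite subgroup $G\subset O(d)$.
\end{thm}

\begin{cor}\label{snc}
Let $X$ be a smooth projective $n$-fold, and $D$ an anticanonical simple normal crossings (snc) divisor with a zero-dimensional stratum. Then its dual complex is PL homeomorphic to the standard sphere $S^{n-1}$.
\end{cor}

\begin{cor}\label{skel}
Let ${\cal X}$ be projective over a pointed smooth curve. Assume that near the special fiber $({\cal X},{\cal X}_{0,red})$ is dlt and $K_{\cal X}+{\cal X}_{0,red}\sim_\Q0$. Then the skeleton is locally PL homeomorphic to finite linear quotients of a Euclidean space. If moreover ${\cal X}$ is smooth, $K_{\cal X}\sim0$, and ${\cal X}_0$ is reduced and snc with a zero-dimensional stratum, then the skeleton is a closed PL manifold.
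\end{cor}

Koll\'ar and Xu treated $\dim X\le4$, and snc pairs of dimension five. Further cases are due to Mauri [Ma] and to Mauri and Moraga [MM]. In general the rational homology and the finiteness of the fundamental group were known, but the torsion in homology was not (see [MM], Section 1). Corollary \ref{snc} also excludes exotic $4$-spheres. This is needed for the last assertion of Corollary \ref{skel} in every dimension greater than four.

\subsection{}

Here is a toy model. For $U=\Gm^d/\{\pm1\}$ the cone over the dual complex is $B=\R^d/\{\pm1\}$. The mirror algebra has a basis consisting of $1$ and the functions $\theta_q=z^q+z^{-q}$, indexed by the integer points of $B$. Its structure constants are non-negative. After normalization at $z=1$ they define a random walk on $B$, and $\theta_q$ becomes the uniform measure on the orbit $\{\pm q\}$. Thus both $\R^d$ and the group can be read from the algebra.

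In general $\theta_q$ is an infinite series, and the integral affine structure on $B$ is singular. We normalize at a minimal positive point of the mirror and let $q\to\infty$. The limiting measures have atoms, and we show that these contain an orbit of a finite linear group. The orbit is our Euclidean coordinate of $q$.

The resulting homeomorphism need not be PL. However, its inverse is given by convex functions, and this is enough to approximate it by a PL homeomorphism.

\subsection{}

Mirror algebras with theta bases were constructed by Gross and Siebert [GS], by Keel and Yu [KY], and by Keel, White and Yu [KWY]. Budur [Bu] obtains a theta basis from loop spaces. We need positivity for singular varieties whose boundary may not be maximal, so we give a direct construction. It uses fusion of formal discs, in the spirit of [BD] and [KV], finite-dimensional models as in [Dr], and contact loci as in [ELM]. Our use of the volume form in Section 6.3 is related to the skeletal curves of [KY].

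Two results of birational geometry are used as black boxes. One is the existence of models with relatively ample boundary ([KX], [MM]). The other is Z.~Xu's theorem on free curves in the smooth locus of a klt Fano variety [Xu]. The preprint [DC] proves that a homeomorphism of PL manifolds which is given, in both directions, by differences of convex functions can be made PL. Our spaces are not manifolds, and we prove the version we need.

\subsection{}

The paper has three parts. Part I is probabilistic. There we axiomatize the mirror algebra and construct the Euclidean structure. Part II contains the PL approximation. In Part III we construct the algebra and deduce the results stated above.

Corollary \ref{skel} is local. We do not prove the conjecture that the skeleton of a maximally degenerate strict Calabi-Yau manifold is itself a sphere.

The letters $c,C$ denote positive constants which may change from line to line. ``Homogeneous'' means positively homogeneous of degree one.

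\part{}

\section{Theta algebras}

\subsection{Definitions}

Let $B\subset\R^l$ be a finite fan of pure dimension $d\ge3$. Assume that each maximal cone $\sigma$ is rational for a lattice $\Lambda_\sigma$ in its linear span, and that these lattices agree on common faces. They define the set $B(\Z)$ and the Lebesgue measure on $B$. We write $m\le q$ for the coordinatewise order on $\R^l$. We assume that $F(q)=\max_iq_i$ is linear on cones and positive on $B\setminus\{0\}$.

Let $A$ be a commutative $\R$-algebra with a basis $\theta_q$, $q\in B(\Z)$, where
$$\theta_0=1,\qquad\theta_p\theta_q=\sum_rN_{pq}^r\theta_r\,.$$
Denote by $A_+$ the cone spanned by the basis, and by $\la g\ra$ the coefficient of $\theta_0$ in $g$.

\begin{defn}
We call $A$ a theta algebra on $B$ if it satisfies the following axioms.
\end{defn}

\begin{description}
\item[Axiom 1.] One has $N_{pq}^r\ge0$, and $N_{pq}^r\ne0$ implies $r\le p+q$.

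\item[Axiom 2.] For every maximal cone $\sigma$ and every closed rational ray $\alpha\subset\sigma$ there is a unital ring homomorphism, called a {\it chart},
$$\theta_q\mapsto\sum_{m\in\Lambda_\sigma,\ m\le q}c_q(m)z^m,\qquad c_q(m)\ge0\,.$$
Here $c_q(q)=1$ for $q\in\sigma$, and $c_q(m)=0$ for $m\in\alpha$, $m\ne q$.

\item[Axiom 3.] For every $q$ there is $g\in A_+$ with $\la\theta_qg\ra>0$. For every $g\in A_+$ the numbers $\la g^k\ra$ grow at most exponentially.
\end{description}

Products of these series involve only finite sums. We denote a chart by the letter $\alpha$. For $r\in\alpha$, the coefficient of $\theta_r$ in any element equals the coefficient of $z^r$ in its image. In particular $\la g\ra$ is the constant term in every chart.

We call $B$ {\it normal} if every cone of dimension $d-1$ lies in at most two maximal cones, and the link of every smaller cone is connected. The $(d-1)$-dimensional cones lying in only one maximal cone form the boundary $\partial B$. The goal of Part I is the following result.

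\begin{thm}\label{flat}
Suppose that $B$ is normal and carries a theta algebra. Then there exist a finite group $G\subset O(d)$, an invariant closed convex cone $K\subset\R^d$ with non-empty interior, and an invariant homogeneous map $\pi:\R^d\to\R^l$ with convex coordinates, such that $\pi$ induces a bi-Lipschitz homeomorphism $K/G\to B$.
\end{thm}

\subsection{Characters}

For $p,q\in\sigma$ the coefficient of $z^{p+q}$ in $\theta_p\theta_q$ is at least $1$. By the two support conditions only $\theta_{p+q}$ contributes to it. Hence
\begin{equation}\label{add}
N_{pq}^{p+q}\ge1\qquad(p,q\in\sigma)\,.
\end{equation}

The exponents occurring in a chart $\alpha$ form a monoid containing $\sigma\cap\Lambda_\sigma$. Let $\Lambda_\alpha$ be its group of invertible elements.

\begin{lmm}
The group $\Lambda_\alpha$ contains $\alpha\cap\Lambda_\sigma$. In particular $\Lambda_\alpha=\Lambda_\sigma$ if the ray $\alpha$ is interior to $\sigma$.
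\end{lmm}

{\it Proof.} Suppose that a lattice point $r\in\alpha$ is not in $\Lambda_\alpha$. Choose $g\in A_+$ with $\la\theta_rg\ra=c>0$. Put $w=1+\theta_r+g$ and $u_k=\la w^k\ra\ge1$. A sequence of exponents with sum zero lies in $\Lambda_\alpha$. So inserting $r$ into such sequences, at any of the possible places, gives distinct sequences. Therefore the coefficient of $\theta_r$ in $w^k$ is at least $ku_{k-1}$, and $u_{k+1}\ge cku_{k-1}$. This contradicts Axiom 3. $\blacksquare$

For the moment we discard in each chart the terms with exponents outside $\Lambda_\alpha$. The result is again a ring homomorphism. We will see in Section 2.3 that nothing has been discarded.

\begin{lmm}\label{cramer}
Consider a multiplicative semigroup of Laurent series with non-negative coefficients and constant terms at most $1$. Suppose that for one of them $0$ is interior to the convex hull of the exponents. Then there is a real covector $\xi$ such that all the series have value at most $1$ at $z^m=e^{\la m,\xi\ra}$.
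\end{lmm}

{\it Proof.} Consider the non-zero Laurent polynomials $\gamma$ with non-negative coefficients which are dominated by one of our series. They form a semigroup. The functions $\log\gamma(e^\xi)$ are convex and Lipschitz, and one of them, say $G_0$, grows linearly at infinity. By Cram\'er's theorem [DZ], $\inf_\xi\gamma(e^\xi)$ is the upper limit of the $k$-th roots of the constant terms of $\gamma^k$. So each of these functions has infimum $\le0$.

Suppose that there is no point where all of them are $\le0$. By compactness there are $G_0,\dots,G_k$ with $\max_iG_i\ge\epp>0$ everywhere. By the minimax theorem some convex combination of them is $\ge\epp$. After adding a small multiple of $G_0$, we can make its coefficients rational and keep its infimum positive. A multiple of this combination is of the form $\log\gamma(e^\xi)$, a contradiction. $\blacksquare$

A {\it character} is a unital homomorphism $\chi:A\to\R$ with $\chi(q):=\chi(\theta_q)\ge0$ for all $q$. We compare characters as functions on $B(\Z)$. Evaluation of the chart $\alpha$ at $z^m=e^{\la m,\xi\ra}$ is denoted by $\psi_\alpha(\xi)$. It is a character when all its values are finite.

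Fix an interior ray in each maximal cone. Choose $W=1+\sum\theta_q$, where the finite sum contains generators of all the monoids $\sigma\cap\Lambda_\sigma$. Take it so large that in each of the fixed charts $0$ is interior to the convex hull of the exponents of $W$.

\begin{lmm}\label{dual}
Characters exist, and each of them satisfies
$$|\log\chi(q)|\le C\,(1+\log\chi(W))\,F(q)\,.$$
The function $h_\chi(q)=\lim_kk^{-1}\log\chi(kq)\le\log\chi(q)$ is convex and homogeneous on the rational points of each cone. For each chart $\alpha$ there is $\xi$ such that $\psi_\alpha(\xi)\le\chi$ and $\la r,\xi\ra=h_\chi(r)$ for $r\in\alpha$.
\end{lmm}

{\it Proof.} By (\ref{add}), $\theta_q$ is dominated by a power of $W$ with exponent $O(F(q))$. This gives the upper bound. It also shows that Lemma \ref{cramer}, applied to the powers of $W/C$, produces a character.

Apply Lemma \ref{cramer} to the elements $g/c$, where $g\in A_+$ and $c>\chi(g)$, in the fixed chart of $\sigma$. We get $\psi_\alpha(\xi)\le\chi$. Then $|\xi|\le C(1+\log\chi(W))$, and $\chi(q)\ge e^{\la q,\xi\ra}$ for $q\in\sigma$. This is the lower bound. By (\ref{add}) the function $\log\chi$ is subadditive on cones, which gives the assertions about $h_\chi$.

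Finally, for lattice points $r\in\alpha$ and $0\ne g\in A_+$ consider the series $z^{-r}e^{h_\chi(r)}g/\chi(g)$. Their constant terms are at most $1$. Lemma \ref{cramer} gives $\xi$ with $\psi_\alpha(\xi)\le\chi$ and $\la r,\xi\ra\ge h_\chi(r)$. The opposite inequality follows from $\chi(kr)\ge e^{k\la r,\xi\ra}$. $\blacksquare$

The next statement is a one-sided form of Ekeland's variational principle. Put $\Psi(\chi)=\int_{F\le1}h_\chi$, where $h_\chi$ is extended by continuity to the open maximal cones.

\begin{lmm}\label{eke}
There is a character $\chi_0$ with the following property. If a character satisfies $\chi\le e^{sF}\chi_0$ with $s\ge0$, then $\Psi(\chi)\ge\Psi(\chi_0)-Cs$. If $s=0$, then $\chi=\chi_0$.
\end{lmm}

{\it Proof.} Fix a small $\epp>0$. Write $\chi'\preceq\chi$ if $\Psi(\chi')\le\Psi(\chi)$ and
$$e^{\epp\Psi(\chi')F}\chi'\le e^{\epp\Psi(\chi)F}\chi\,.$$
This is a partial order. Below a given character we have $\log\chi'(W)\le C+C\epp(1+\log\chi'(W))$ by Lemma \ref{dual}. So $\chi'(W)$ and $\Psi(\chi')$ are bounded there.

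A decreasing chain therefore converges to a character $\chi_\infty$. Since $\Psi$ is monotone, $\Psi(\chi_\infty)$ is at most the limit of $\Psi$ along the chain. Hence $\chi_\infty$ is a lower bound of the chain. By Zorn's lemma there is a minimal element $\chi_0$. It has the required property with $C=1/\epp$. $\blacksquare$

\subsection{Counting estimates}

Put $h_0=h_{\chi_0}$. By Lemmas \ref{dual} and \ref{eke}, each chart has a point $\xi_\alpha$ with $\psi_\alpha(\xi_\alpha)=\chi_0$ and $\la r,\xi_\alpha\ra=h_0(r)$ on $\alpha$. In this chart define measures
$$\kappa_q(m)=c_q(m)\,e^{\la m,\xi_\alpha\ra-h_0(q)}\,.$$
The total mass of $\kappa_q$ is $a(q)=\chi_0(q)e^{-h_0(q)}\ge1$. It does not depend on the chart. The following inequality is the basic estimate of Part I.

\begin{prp}\label{liou}
In every chart $\sum_q\kappa_q(m)\le1$ for all $m$.
\end{prp}

{\it Proof.} For a finite set $I\subset B(\Z)$ put $g_I=\prod_{q\in I}\frac12(1+\theta_q/\chi_0(q))$. We claim that for every $\epp>0$ there are $k\ge1$ and $g\in A_+$ with $\chi_0(g)=1$ and $\la g_I^kg\ra\ge e^{-\epp k}$. Otherwise Lemma \ref{cramer} applies to the elements $e^{\epp k}g_I^kg/\chi_0(g)$, $k\ge0$. It gives a character $\chi\le\chi_0$ with $\chi(g_I)\le e^{-\epp}$, contrary to Lemma \ref{eke}.

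Taking powers, we obtain elements $w_j=g_{I_j}^{k_j}g_j$ such that the sets $I_j$ exhaust $B(\Z)$, $k_j\to\infty$, $\chi_0(w_j)=1$ and $\log\la w_j\ra=o(k_j)$. Let $\mu_j$ be the probability measure formed by the terms of $w_j$ evaluated at $\xi_\alpha$.

We now use the ratio argument of Chung and Erd\H{o}s [CE]. A given $m\in\Lambda_\alpha$ occurs in some $\theta_q$. So for large $j$ the measure $\mu_j$ has $k_j$ convolution factors which dominate $c(\delta_0+\delta_m)$. View each of them as tossing, with probability $2c$, a fair coin between $0$ and $m$. Outside an exponentially rare event there are at least $ck_j$ tosses, and the proportion of heads is close to $1/2$. In this range consecutive binomial probabilities have ratio close to $1$. Hence, for each $\epp>0$ and large $j$,
$$|\mu_j(m)-\mu_j(0)|\le\epp\mu_j(0)+e^{-c(\epp)k_j}\,.$$
Since $\mu_j(0)=\la w_j\ra$, we get $\mu_j(m)/\mu_j(0)\to1$.

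Apply this with $m=q$ in a chart whose ray contains $q$. It shows that the coefficient of $\theta_q$ in $w_j/\la w_j\ra$ tends to $e^{-h_0(q)}$. In an arbitrary chart Fatou's lemma now gives $\sum_q\kappa_q(m)\le\lim\mu_j(m)/\mu_j(0)=1$. $\blacksquare$

\begin{lmm}\label{lower}
If $L$ is large and $\chi\le e^{F/L}\chi_0$, then
$$\sum_{F(q)\le L}\chi(q)e^{-h_0(q)}\ge cL^d\,.$$
\end{lmm}

{\it Proof.} The function $u=h_\chi-h_0$ satisfies $Lu\le F$ and $\int_{F\le1}Lu\ge-C$. So $Lu\ge-C'$ on most of $\{F\le1\}$. The functions $h_\chi$ are convex and uniformly bounded there. Hence they are uniformly Lipschitz on compact subsets of the open maximal cones. It follows that $u(q)\ge-C''$ at $cL^d$ lattice points with $F(q)\le L$. It remains to use $\chi\ge e^{h_\chi}$. $\blacksquare$

Let $\Xi_\sigma$ be the open cone of covectors on $\Lambda_\sigma$ which are combinations of the coordinates of $\R^l$ with positive coefficients. For $\xi\in\Xi_\sigma$ we have
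\begin{equation}\label{side}
\la m,\xi\ra\le CF(q)-c|m|\qquad\mbox{whenever }m\le q\,.
\end{equation}
Perturbing and rescaling $F_{|\sigma}$, choose $\eta\in\Xi_\sigma$ which is non-negative on $\sigma$ and satisfies (\ref{side}) with $C=1$.

Apply Lemma \ref{lower} to $\psi_\alpha(\xi_\alpha+\eta/L)$. By Proposition \ref{liou},
\begin{equation}\label{damp}
cL^d\le\sum_{F(q)\le L}\sum_m\kappa_q(m)e^{\la m,\eta\ra/L}\le\sum_{m\in\Lambda_\alpha}e^{1-c|m|/L}\,.
\end{equation}
Thus $\Lambda_\alpha$ has rank $d$. Every exponent then has a positive multiple in $\Lambda_\alpha$, so it is invertible. Hence $\Lambda_\alpha=\Lambda_\sigma$ in every chart.

It follows that the covector $\xi$ of Lemma \ref{dual} satisfies $\la q,\xi\ra\le h_\chi(q)$ on all of $\sigma$. In other words, it is a subgradient along $\alpha$. So $h_\chi$ is a finite supremum of linear functions on a polyhedral cone, in the sense that its values are finite, and it extends continuously to $B$. Subdividing the cones finely and using the subadditivity of $\log\chi$, we obtain
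\begin{equation}\label{unif}
\log\chi(q)=h_\chi(q)+o(|q|)\,.
\end{equation}

\begin{lmm}\label{upper}
One has $\sum_{F(q)\le L}a(q)\le CL^d$ for $L\ge1$.
\end{lmm}

{\it Proof.} The sum equals $\chi_0(g)$, where $g=\sum_{F(q)\le L}e^{-h_0(q)}\theta_q$. Estimate the coefficient of $\theta_r$ in $g^k$ in a chart with $r\in\alpha$, by evaluating at $\xi_\alpha+\eta/L$. By the second inequality of (\ref{damp}) it is at most $(CL^d)^ke^{-h_0(r)}$. There are $O(k^d)$ terms, and for them $\chi_0(r)=e^{h_0(r)+o(k)}$. Take $k$-th roots and let $k\to\infty$. $\blacksquare$

\begin{lmm}\label{lip}
If $\chi\le e^{sF}\chi_0$ with $s>0$, then $h_\chi-h_0$ is $Cs$-Lipschitz on $B$.
\end{lmm}

{\it Proof.} In a chart $\alpha$ write the subgradient of $h_\chi$ given by Lemma \ref{dual} as $\xi_\alpha+s\omega$. It suffices to bound $|\omega|$ independently of $\alpha$.

By H\"older's inequality $\psi_\alpha(\xi_\alpha+t\omega)\le e^{tF}\chi_0$ for $0\le t\le s$. Put $\rho=\sum_{F(q)\le L}\kappa_q\le1$. For large $L$, Lemmas \ref{lower} and \ref{upper} give
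$$\sum_m\rho(m)e^{\la m,\eta+\omega\ra/2L}\ge cL^d,\qquad\sum_m\rho(m)\left(1+e^{\la m,\omega\ra/L}\right)\le CL^d\,.$$
Consider the region $|m|\le TL$, $|\la m,\omega\ra|\le TL$. Outside it, each term of the first sum is at most $Ce^{-cT}$ times the corresponding term of the second. So for a fixed large $T$ the region contains at least $c'L^d$ lattice points. Letting $L\to\infty$ we get $|\omega|\le C$. $\blacksquare$

\section{The scaling limit}

\subsection{Atoms}

From now on we fix one chart $\alpha$. We identify $\Lambda_\sigma$ with $\Z^d$ and write $\Xi=\Xi_\sigma$. For $\xi\in\Xi$ put
$$H(q,\xi)=\lim_{s\downarrow0}s^{-1}\left(h_{\psi_\alpha(\xi_\alpha+s\xi)}(q)-h_0(q)\right)\,.$$
By convexity in $s$ the quotient decreases as $s\downarrow0$. By (\ref{side}) and Lemma \ref{lip} it is uniformly Lipschitz in $q$. So $H$ is finite, homogeneous and Lipschitz in $q$, and the convergence is locally uniform. Also $H$ is convex and homogeneous in $\xi$. Since $\chi\ge e^{h_\chi}$, we have
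\begin{equation}\label{laplace}
\sum_m\kappa_q(m)e^{\la m,\xi\ra}\ge e^{H(q,\xi)}\,.
\end{equation}

\begin{lmm}\label{atom}
Fix $\xi\in\Xi$ and $\delta,a_0>0$. For large $L$ and $F(q)\le L$ one has:
\begin{description}
\item[a)] $\kappa_q\{\la m,\xi\ra>H(q,\xi)+\delta L\}\le e^{-cL}$;
\item[b)] $\kappa_q\{\la m,\xi\ra\ge H(q,\xi)-\delta L\}\ge2/3$, provided that $a(q)\le a_0$.
\end{description}
\end{lmm}

{\it Proof.} For small fixed $s$, formula (\ref{unif}) gives
$$\sum_m\kappa_q(m)e^{s\la m,\xi\ra}\le e^{s(H(q,\xi)+\delta L/2)+o(L)}\,.$$
This implies a). By (\ref{laplace}), $\sum_m\kappa_q(m)e^{T(\la m,\xi\ra-H(q,\xi))/L}\ge1$. The terms outside the set in b) contribute at most $a_0e^{-T\delta}$. Fix $T$ so that this is small, and apply a) with a tolerance much smaller than $1/T$. This gives b). $\blacksquare$

Suppose that $H(x,\cdot)$ is differentiable at $\xi$, with gradient $v$. Then $v$ is the only vector such that $\la v,\cdot\ra\le H(x,\cdot)$ with equality at $\xi$. So if $q/L$ is close to $x$ and $a(q)\le a_0$, the measure $\kappa_q$ has mass at least $1/2$ where $m/L$ is close to $v$. By Lemma \ref{upper}, the set of $x$ with $F(x)<1$ at which there are more than $k$ gradients has measure $O(1/k)$. Hence {\it for almost every $x$ the function $H(x,\cdot)$ is a maximum of finitely many linear functions}.

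A {\it sector} is an open simplex $S$ with rational vertices whose closure lies in $\Xi$. Let $C_S\subset B$ be the closed cone of those $x$ for which $H(x,\cdot)$ is linear on $S$. Let $\Phi_S:B\to\R^d$ be the homogeneous Lipschitz map such that $\la\Phi_S(x),\cdot\ra$ agrees with $H(x,\cdot)$ on a fixed basis contained in $S$. For $x\in C_S$ they agree on all of $S$.

Introduce measures on $B\times\R^d$ by
$$\kappa^L=L^{-d}\sum_{q,m}\kappa_q(m)\,\delta_{(q/L,m/L)}\,.$$
By Proposition \ref{liou} and Lemmas \ref{upper} and \ref{atom}, every vague limit $\kappa$ of these measures has the following properties:
\begin{description}
\item[K1] its projection to $\R^d$ is at most the Lebesgue measure, and its projection to $B$ is locally finite;
\item[K2] on its support $\la m,\xi\ra\le H(q,\xi)$ for all $\xi\in\Xi$;
\item[K3] it dominates one half of the Lebesgue measure of $C_S$, placed on the graph of $\Phi_S$.
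\end{description}

\subsection{Jumps}

Put $\mu_q=\kappa_q/a(q)$ and
$$P(p,q;r)=N_{pq}^r\,\frac{\chi_0(r)}{\chi_0(p)\chi_0(q)}\,.$$
For fixed $p$ this is a Markov kernel from $q$ to $r$, and $\mu_p*\mu_q=\sum_rP(p,q;r)\mu_r$. Compute $N_{pq}^r$ in a chart whose ray contains $r$. Proposition \ref{liou} for that chart gives
\begin{equation}\label{sub}
\sum_qa(q)P(p,q;r)=a(r)\sum_q(\mu_p*\kappa_q)(r)\le a(r)\,.
\end{equation}

It follows that jumps are short on average:
\begin{equation}\label{flux}
\sum_{F(q)\le L}a(q)\sum_rP(p,q;r)\,|r-q|\le CF(p)L^d\,.
\end{equation}
Indeed, let $f$ be either $F$ or $F$ plus a small positive multiple of a coordinate. A jump increases $f$ by at most $f(p)$. By (\ref{sub}), the mass entering $\{f\le\lambda\}$ is at most the mass leaving it. Integrate over $0\le\lambda\le CL$ and use Lemma \ref{upper}. This bounds the mean of $|f(r)-f(q)|$, and (\ref{flux}) follows.

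\begin{prp}\label{jump}
There is a vague limit $\kappa$ with the following property. For almost every $x\in B$ there is a measure $\nu_x$ on $\{(p,v)\in B\times T_xB\,|\,v\le p\}$ such that
$$(id\times D\Phi_S(x))_*\nu_x=\kappa$$
for all sectors $S$ with $x\in C_S$.
\end{prp}

The point is that $\nu_x$ does not depend on $S$.

{\it Proof.} We use two scales $\ell\ll L$. Choose a sequence $L\to\infty$ along which $\kappa^L$ and its projection to $B$ converge. After rescaling we may assume that the limits do not charge $\{F=1\}$. For a sector $S$ put
$$E_\delta=\{(q,m)\,|\,dist(q,C_S)\le\delta L,\ |m-\Phi_S(q)|\le\delta L\}\,.$$
Let $\delta=\delta(L)$ tend to zero so slowly that $\ell=\delta^{3/4}L\to\infty$, and that for each $S$ the following holds over $\{F\le L\}$.
\begin{enumerate}
\item The $\kappa^L$-mass of $E_{\sqrt\delta}\setminus E_\delta$ tends to zero.
\item At a fixed $\xi\in S$, the mass in Lemma \ref{atom}a) tends to zero uniformly.
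\item One has $\kappa_q(E_\delta)\ge1/2$ for all but $o(L^d)$ lattice points $q$ at bounded distance from $C_S$.
\end{enumerate}
Condition 1 can be met because both masses tend to the limiting mass of the graph of $\Phi_S$ over $C_S$. Passing to a subsequence, let $\kappa=\lim\kappa^\ell$.

Fix $S$ and a lattice point $p=O(\ell)$. All estimates below are uniform in $p$. By the convolution identity there is a measure on quadruples $(q,m,w,r)$ with $F(q)\le L$ such that
$$(q,m,w)\mbox{ has law }L^{-d}\kappa_q(m)\mu_p(w)\,,$$
$$(q,r,m')\mbox{ has law }L^{-d}a(q)P(p,q;r)\mu_r(m'),\qquad m'=m+w\,.$$
Its total mass is bounded. We write ${\bf E}$ for the integral.

By (\ref{sub}) the law of $(r,m')$ is at most $L^{-d}\kappa_r(m')$. It is supported in $\{F\le L+O(\ell)\}$ and has the same mass as the law of $(q,m)$. Hence these two laws differ by $o(1)$ in total variation.

Consider the events $E=\{(q,m)\in E_\delta\}$ and $E'=\{(r,m')\in E_\delta\}$. By (\ref{flux}) and condition 2, outside a set of mass $C/T+o(1)$ we have $|r-q|\le T\ell$ and $\la m,\xi\ra\le H(q,\xi)+\delta L$. On $E'$ these imply $\la w,\xi\ra\ge-CT\ell$, so $|w|\le CT\ell$ by (\ref{side}). Then $(q,m)\in E_{\sqrt\delta}$. By condition 1 the set $E'\setminus E$ has mass $o(1)$. The masses of $E$ and $E'$ differ by $o(1)$, so these events coincide up to mass $o(1)$. On their intersection
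\begin{equation}\label{step}
w=\Phi_S(r)-\Phi_S(q)+o(\ell)\,.
\end{equation}

Put $b(q)=\mu_q(E_\delta)$. Given $q$, the probability of $E$ is $b(q)$. Given $q$ and $r$, the probability of $E'$ is $b(r)$. Therefore ${\bf E}\,b(q)b(r)={\bf E}\,b(q)^2+o(1)$. Also ${\bf E}\,b(r)^2={\bf E}\,b(q)^2+o(1)$. We conclude that ${\bf E}(b(r)-b(q))^2\to0$.

The variable $w$ is independent of $(q,m)$. So (\ref{step}) implies, for any bounded Lipschitz function $\varphi$, that
\begin{equation}\label{test}
{\bf E}\,b(q)\left|\sum_w\mu_p(w)\varphi\Big(\frac w\ell\Big)-\sum_rP(p,q;r)\varphi\Big(\frac{\Phi_S(r)-\Phi_S(q)}\ell\Big)\right|\to0\,.
\end{equation}

For $F(x)<1$ let $q$ be a lattice point nearest to $Lx$. Define
$$\nu_x^L=\ell^{-d}\sum_{p,r}a(p)P(p,q;r)\,\delta_{(p/\ell,(r-q)/\ell)}\,.$$
This measure does not involve $S$. Sum (\ref{test}) over $p$ with weights $\ell^{-d}a(p)$, and use condition 3, which says that $a(q)b(q)\ge1/2$. We find that the image of $\nu^L_x$ under
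$$(p,v)\mapsto\left(p,\ \ell^{-1}(\Phi_S(q+\ell v)-\Phi_S(q))\right)$$
tends to $\kappa$ in measure for $x\in C_S$. Along a subsequence this holds almost everywhere, for all $S$.

By (\ref{flux}) and Fatou's lemma, for almost every $x$ there is a further subsequence along which $\nu^L_x$ has bounded first moments in $v$ over bounded sets of $p$. We may assume that it converges, with no loss of mass, to a measure $\nu_x$. If $\Phi_S$ is differentiable at $x$, the displayed maps converge to $id\times D\Phi_S(x)$. The condition $v\le p$ comes from Axiom 1. Finally, $D\Phi_S$ is constant along rays, so the restriction $F(x)<1$ is harmless. $\blacksquare$

\subsection{The group}

Let $G$ be the group of all $g\in GL(d,\R)$ such that $id\times g$ preserves $\kappa$. Disintegrate $\kappa$ into probability measures $\kappa_x$, $x\in B$. By {\bf K3}, for almost every $x\in C_S$ the point $\Phi_S(x)$ is an atom of $\kappa_x$. A countable dense subgroup of $G$ preserves almost all $\kappa_x$, so it permutes the finitely many atoms of a given mass. Thus these points have finite $G$-orbits. By {\bf K1} and {\bf K3} they span $\R^d$. Hence $G$ is finite. We choose an invariant Euclidean metric.

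By {\bf K1} the maps $D\Phi_S(x)$ in Proposition \ref{jump} are invertible. If $x\in C_S\cap C_{S'}$, then
$$D\Phi_{S'}(x)\,D\Phi_S(x)^{-1}\in G\,.$$
By homogeneity $D\Phi_S(x)x=\Phi_S(x)$. So for almost every $x$ all the gradients of $H(x,\cdot)$ lie in one orbit $o(x)$. This orbit lies in the support of $\kappa_x$, and {\bf K2} gives
\begin{equation}\label{orbit}
H(x,\xi)=\max_{m\in o(x)}\la m,\xi\ra\,.
\end{equation}

For two orbits, the difference of the right hand sides of (\ref{orbit}) is linear on a convex set occupying at least $|G|^{-2}$ of a fixed ball in $\Xi$. Hence its maximum modulus on that ball controls the distance between the orbits. So $o$ extends to a homogeneous Lipschitz map $B\to\R^d/G$, and (\ref{orbit}) holds everywhere.

In particular the maps $D\Phi_S(x)$, for almost all $x\in C_S$, are bounded independently of $S$. By {\bf K1} and {\bf K3} we have $|\det D\Phi_S(x)|\ge1/2$ almost everywhere on $C_S$. So the inverse maps are bounded too. Define
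$$\pi_i(m)=\sup\,\left(D\Phi_S(x)^{-1}gm\right)_i\,,\qquad1\le i\le l\,.$$
The supremum is over $g\in G$, all sectors $S$, and all $x\in C_S$ outside the null sets excluded above. These functions are finite, convex, homogeneous and invariant.

Since $\nu_x$ is supported in $\{v\le p\}$, we have $\pi(m)\le p$ on the support of $\kappa$. Hence $\pi(o(x))\le x$. The opposite inequality follows from $D\Phi_S(x)^{-1}\Phi_S(x)=x$. By continuity $\pi(o(x))=x$ for all $x\in B$.

Let $K_0\subset\R^d$ be the union of the orbits $o(x)$. It is a closed invariant cone. We have proved that $\pi$ induces a bi-Lipschitz homeomorphism $K_0/G\to B$.

\subsection{Convexity}

For $\xi\in\Xi$ with trivial stabilizer consider the Dirichlet chamber
$$D_\xi=\{m\,|\,\la m,\xi\ra>\la gm,\xi\ra\mbox{ for all }g\ne1\}\,.$$

\begin{lmm}\label{conv}
The cone $K_0\cap D_\xi$ is convex.
\end{lmm}

{\it Proof.} Let $m_1\in o(p)$ and $m_2\in o(q)$ lie in $D_\xi$. It suffices to show that $m_1+m_2\in K_0$ when $p,q$ are lattice points.

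Put $\chi=\psi_\alpha(\xi_\alpha+s\xi)$. Choose $r_k$ maximizing $N_{kp,kq}^r\chi(r)$. For every character $\chi'$ we have
$$\frac{\chi'(r_k)}{\chi(r_k)}\le O(k^d)\,\frac{\chi'(kp)\chi'(kq)}{\chi(kp)\chi(kq)}\,.$$
Take $\chi'=\psi_\alpha(\xi_\alpha+s\xi')$. Pass to a limit point of $r_k/k$ using (\ref{unif}), and then to a limit point $r$ as $s\to0$. For $\xi'$ near $\xi$ we get
$$H(r,\xi')-H(r,\xi)\le\la m_1+m_2,\xi'-\xi\ra\,.$$
By (\ref{orbit}) this forces $m_1+m_2\in o(r)$. $\blacksquare$

Let $O_\xi$ be the closure of $K_0\cap D_\xi$. Almost all orbits $o(x)$ avoid any given hyperplane, so $K_0$ is the union of the convex cones $gO_\xi$.

{\it Proof of Theorem \ref{flat}.} Let ${\cal C}$ be a closed chamber of the subgroup generated by the reflections in $G$, and let $G_1$ be its stabilizer. If there are no reflections, then ${\cal C}=\R^d$. The group $G_1$ contains no reflections, and $B=K_1/G_1$ with $K_1=K_0\cap{\cal C}$.

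Points over $B\setminus\partial B$ are interior to $K_1$. Indeed, near such a point the fundamental chain of $B$ is a non-zero $d$-cycle modulo $2$ in $\R^d/G_1$. Such a cycle has full support.

Let $\Omega$ be a component of the interior of $K_1$. We claim that it is convex. It suffices to show that if two sides $ab$, $bc$ of a triangle in general position lie in $\Omega$, then so does its interior. Sweep the triangle by strictly convex arcs from $a$ to $c$, starting from the broken line $abc$. Suppose that the first arc which leaves $\Omega$ does so at a point $z$. Near $z$ the outer side of this arc lies in $\Omega$. The point $z$ is interior to ${\cal C}$, so its stabilizer $G_z$ lies in $G_1$.

If $G_z$ is trivial, then $z$ lies in some $gD_\xi$. By Lemma \ref{conv} the set $K_1$ is convex near $z$. So $z$ is interior to $K_1$, a contradiction.

Otherwise, by general position, $G_z$ is a group of rotations about a subspace $Y$ of codimension two which is transversal to the triangle. For the same reason, for $\xi$ in a countable dense set, every $gO_\xi$ containing $z$ contains a neighborhood of $z$ in $Y$. Thus the tangent cone of $K_0$ at $z$ is invariant under translations by $Y$, and it contains a half-space. It is also $G_z$-invariant, so it equals $\R^d$.

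For a vector $v\notin Y$, a small truncated cone around $v$ with apex $z$ lies in some $gD_\xi$. There $K_0$ is convex, so $gO_\xi$ contains a smaller such cone, as well as a neighborhood of $z$ in $Y$. Finitely many of these convex sets cover a neighborhood of $z$. Again $z$ is interior, and the claim follows.

Let $K$ be the closure of $\Omega$, and let $G_2\subset G_1$ be its stabilizer. By normality $B\setminus\partial B$ is connected, and locally connected at each point of $B$. So $G_1$ permutes transitively the components of the interior of $K_1$, and the stabilizer of a point permutes transitively those adjacent to it. Hence $K/G_2\to B$ is a homeomorphism. Its inverse is locally Lipschitz, with a uniform constant, inside the maximal cones. So it is Lipschitz, and the theorem holds with the group $G_2$. $\blacksquare$

\part{}

\section{PL approximation}

\begin{thm}\label{pl}
Suppose that a normal fan $B$ satisfies the conclusion of Theorem \ref{flat}. Then, for a possibly different finite group $G\subset O(d)$, there are an invariant complete simplicial fan in $\R^d$ and an invariant map, linear on its cones, which induces a homeomorphism $\R^d/G\to B$.
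\end{thm}

\subsection{Semismoothness}

If $K\ne\R^d$, it has an invariant interior vector. In suitable orthogonal coordinates $K=\{t\ge\phi(y)\}$, where $\phi$ is convex and invariant. Replace $\pi$ by the map $(y,t)\mapsto\pi(y,|t|+\phi(y))$, and $G$ by $G\times\Z/2$. So in all cases we have a homogeneous map $\pi$ inducing a bi-Lipschitz homeomorphism $\R^d/G\to B$.

Let ${\cal J}(x)$ be the set of limits of $D\pi(x_i)$ as $x_i\to x$. Here the $x_i$ run through a set of full measure on which the maps involved are differentiable and the stabilizers are trivial. The maps $J\in{\cal J}(x)$ are uniformly bounded from above and below, and $Jx=\pi(x)$. They also have the following property, introduced by Mifflin [Mi].

\medskip\noindent
{\bf Semismoothness.} For every $a$, as $x\to a$ and for $J\in{\cal J}(x)$,
$$J(x-a)=\pi(x)-\pi(a)+o(|x-a|)\,.$$

Indeed, for a convex function $f$ the number $J(x-a)$ lies between $f(x)-f(a)$ and $f(2x-a)-f(x)$. Both agree with the directional derivative at $a$ up to $o(|x-a|)$. The property passes to our composition by the chain rule.

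\subsection{Decomposition into stars}

Fix an invariant polyhedral norm $\|\cdot\|$ whose gradients are within $1/100$ of those of the Euclidean norm.

\begin{lmm}\label{stars}
Let $\Sigma\subset\R^d$ be an invariant finite complex of convex polytopes, and $\delta$ any positive function on it. Then there are a finite invariant set of centers $a\in\Sigma$ and polyhedra $\Sigma_a\subset\Sigma$, chosen equivariantly, such that:
\begin{description}
\item[a)] the cone $a*\Sigma_a$ is a neighborhood of $a$ in $\Sigma$, lies within distance $\delta(a)$ of $a$, and meets only cells containing $a$;
\item[b)] the open cones form a partition of the complement of $\Sigma'=\bigcup_a\Sigma_a$;
\item[c)] $\Sigma'$ is an invariant complex, in which the intersections of the $\Sigma_a$ with the cells of $\Sigma$ are subcomplexes;
\item[d)] for each cell $\tau\subset\Sigma_a$ and each $x\in\tau$, the distance from $a$ to the affine span of $\tau$ is at least $|x-a|/12$.
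\end{description}
\end{lmm}

{\it Proof.} Decrease $\delta$ so that it is invariant, takes values in powers of $2$, and is at most half of the original function. Also arrange that the $2\delta(a)$-ball around $a$ meets only cells containing $a$, and contains no other point of the orbit of $a$.

As in the Besicovitch covering lemma, select orbits one after another. Each time take a point with the largest $\delta$ outside the open balls $\|x-a\|<\delta(a)$ already selected. Distinct centers satisfy $\|a-b\|\ge\max(\delta(a),\delta(b))$. The process stops. Otherwise the radii would tend to zero, so the balls would cover $\Sigma$, and then finitely many of them would do so.

Put $\phi_a(x)=\|x-a\|-\delta(a)$, and assign to $a$ the part of $\Sigma$ where $\phi_a$ is minimal. The minimum is negative everywhere. Suppose that $\phi_a(x)=\phi_b(x)<0$. The vectors $u=x-a$ and $v=x-b$ satisfy $\|u-v\|\ge\max(\|u\|,\|v\|)$. By the triangle inequality, the corresponding unit vectors are at distance at least $1$. So the angle between $u$ and $v$ is at least $50^\circ$.

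The function $\phi_a-\phi_b$ is negative at $a$ and non-decreasing along rays from $a$. We have just seen that at such a point $x$ it grows with slope at least $1/4$. Hence the part assigned to $a$ is the cone over its frontier $\Sigma_a$.

Subdivide $\Sigma'$ so that all the $\phi_a$ are affine on its cells. A cell $\tau\subset\Sigma_a$ lies in the zero set of an affine piece of some $\phi_a-\phi_b$. This piece has gradient of length at most $3$, and its value at $a$ is at most $-|x-a|/4$. This gives d). $\blacksquare$

\subsection{Proof of Theorem \ref{pl}}

Let $\Sigma^0$ be the unit sphere of $\|\cdot\|$. Applying Lemma \ref{stars} to $\Sigma^{j-1}$ we obtain {\it centers of level $j$} and a complex $\Sigma^j$ of dimension at most $d-1-j$. The points of $\Sigma^{d-1}$ are the centers of level $d$. Iterated coning gives an invariant triangulation of $\Sigma^0$. Its maximal simplices are $(a_1,\dots,a_d)$, where $a_j$ has level $j$ and $a_i\in\Sigma_{a_j}$ for $i>j$.

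We choose the functions $\delta$ inductively so that the following holds. Let $a_1*\dots*a_j*\tau$ be a $(d-1)$-dimensional piece obtained after $j$ steps, with $\tau$ a cell of $\Sigma^j$. Let $e$ be a non-zero $(d-j)$-vector of the linear span of $\tau$. Then for all $x\in\tau$ and $J\in{\cal J}(x)$
\begin{equation}\label{wedge}
\begin{split}
|\pi(a_1)\wedge\dots\wedge\pi(a_j)\wedge Je&-J(a_1\wedge\dots\wedge a_j\wedge e)|\\
&\le\frac j{2d}\,|J(a_1\wedge\dots\wedge a_j\wedge e)|\,.
\end{split}
\end{equation}
For $j=0$ this is trivial. At the next step consider a center $a\in\tau$, a cell $\tau'\subset\tau\cap\Sigma_a$ of codimension one in $\tau$, and a point $x\in\tau'$. Write $e=a\wedge e'$, where $e'$ corresponds to $\tau'$. Semismoothness and $Jx=\pi(x)$ give
$$Ja=\pi(a)+o(|x-a|)\,.$$
By Lemma \ref{stars}d) we have $|x-a|\,|e'|\le C|e|$. So replacing $Ja$ by $\pi(a)$ in the first term of (\ref{wedge}) changes it by $o(|e|)$. This estimate depends only on $a$ and on the finitely many earlier choices. Hence (\ref{wedge}) holds for $j+1$ if $\delta(a)$ is small.

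The {\it carrier} of a point of $B$ is the smallest cone containing it. We also take $\delta(a)$ so small that the $\delta(a)$-ball meets only its translates by $G_a$, and that $\pi$ maps it into the open star of the carrier of $\pi(a)$. Then along the vertices of a simplex the stabilizers decrease and the carriers increase.

Let $\pi'$ be linear on the cone over each simplex and equal to $\pi$ at the vertices. It is invariant, and it maps the cone over $(a_1,\dots,a_d)$ into the carrier of $\pi(a_d)$. Apply (\ref{wedge}) with $j=d-1$ and $e=a_d$. It shows that $\pi'$ is non-degenerate on this cone, so the carrier is a maximal cone. It also shows that $\pi'$ has the same orientation as the local homeomorphism $\pi$ near $a_d$.

Consider two maximal simplices with a common facet, and let $b$ be the last vertex of the facet. The carrier of $\pi(b)$ has dimension at least $d-1$. The group $G_b$ fixes the facet, so it is either trivial or generated by the reflection in it.

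In the first case $\pi$ embeds a ball around $b$ into the open star of the carrier, which is an orientable manifold. This ball contains the last vertices of both simplices. So both are mapped with the same orientation, and there is no fold. In the second case the two simplices are mirror images, and the facet is mapped into $\partial B$.

Thus the induced map $\R^d/G\to B$ is proper and finite-to-one, and it is a covering outside a subpolyhedron of codimension two. If the first function $\delta$ is small, then $\pi'$ is uniformly close to $\pi$ on $\Sigma^0$. Comparing local degrees over a point deep inside a maximal cone, we see that the covering has one sheet. Since $B$ is normal, a subpolyhedron of codimension two does not disconnect it locally. Hence no point has two preimages, and the map is a homeomorphism. $\blacksquare$

\part{}

It remains to construct a theta algebra on the cone over the dual complex.

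The link of a cell in the dual complex of a dlt log Calabi-Yau pair is the dual complex of the corresponding stratum, which is again such a pair. These complexes have pure dimension, and they are connected unless they consist of two points ([KX], Theorem 2 and Paragraphs 15, 16). So Theorem \ref{main} is immediate for $d\le2$, and for $d\ge3$ the cone is normal. We assume that $d\ge3$.

\section{Reduction to the affine case}

\subsection{Removing the fractional boundary}

We may assume that $X$ is $\Q$-factorial. Choose $m\ge3$ such that $mK_X$ is Cartier and there is a rational $m$-canonical form $\omega$ with divisor $-m\Delta$. Write $\omega=\omega_0^{\otimes m}/s$, where $\omega_0$ is a rational top form and $s\in\C(X)$. Over $\C(X)$ consider the hypersurface
$$sx_0^m+x_1^m+\dots+x_{m-1}^m=0$$
in ${\bf P}^{m-1}$. Let $\Omega$ be the product of $\omega_0$ and the residue form of this hypersurface. A change of $\omega_0$ only rescales $x_0$.

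The powers $x_i^m$ define a map to a ${\bf P}^{m-2}$-bundle over $X$. Let $Y$ be the normalization of this bundle in the function field of the hypersurface. It is equidimensional over $X$. At a point of codimension one in $X$ take $\omega_0$ to be a local generator. Then $s$ is regular and the hypersurface is normal, so it coincides with $Y$ there. Hence $div\,\Omega=0$ on $Y$.

Over the cover $X'$ obtained by adjoining $s^{1/m}$, the variety $Y$ becomes birational to the product of $X'$ and a Fermat hypersurface. The form $\Omega$ becomes the product of $\omega^{1/m}$ and a holomorphic volume form. Log discrepancies are multiplied by ramification indices under finite covers ([KM], 5.20). It follows that $(Y,0)$ is log canonical. Its dual complex and $D(X,\Delta)$ are both equal to the Galois quotient of the complex defined by $\omega^{1/m}$ on $X'$.

Now we use [MM], Theorem 1.7. It says that a log Calabi-Yau pair has a crepant birational dlt model with a fibration, such that every log canonical center dominates the base, and the reduced part of the boundary is the support of an effective relatively ample divisor. Apply it to $(Y,0)$, and pass to the generic fiber, which has the same dual complex.

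We obtain a geometrically integral projective dlt pair over a finitely generated field $k_0\supset\C$. Let $k\simeq\C$ be the algebraic closure of $k_0$, and denote the pair over $k$ by $(X,D)$. Put $n=\dim X$. The divisor $D$ is reduced, there is a top form $\Omega$ with divisor $-D$, and $U=X\setminus D$ is affine.

Let $B$ be the cone over the dual complex of $(X,D)$. Its integer points are the integer-valued valuations which are monomial along the strata of $D$. The Galois group acts on $B$ through a finite group $\Gamma$. The cone over the original dual complex is $B/\Gamma$ ([KX], Section 3).

\subsection{Coordinates}

The maximal cones of $B$ correspond to the minimal strata $Z$ of $D$. For each $Z$ choose an affine neighborhood $X_Z$ of its generic point and an \'etale map
$$(z,y):X_Z\to{\bf A}^d\times\Gm^{n-d}$$
such that $D=\{z_1\cdots z_d=0\}$ and all strata are irreducible in $X_Z$. The residue $\Omega_Z$ is holomorphic on every smooth model of $Z$, because $Z$ is klt with trivial canonical class.

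Choose a Galois invariant non-empty open set $V$ which is principal in $U$ and in each $X_Z$. Shrinking it, we may assume that $\OO(U)$, the rings $\OO(X_Z)$, and the ideals of the strata in $X_Z$ are generated by units of $V$. Choose a Galois invariant family $g_1,\dots,g_l\in\OO(U)$ of units of $V$ which generates the algebra $\OO(U)$ and the group $\OO(V)^\times/k^\times$, with $V=\{g_1\ne0\}$. Then $V$ is closed in $\Gm^l$, and each of its units is a monomial up to a constant.

A valuation $p$ has the {\it pole vector} $(-p(g_i))_i\in\R^l$. For $p\in B$ this vector determines the center and the weights of $p$. So we identify $B$ with its image in $\R^l$. Each non-zero $p\in B$ has a positive coordinate, since it has no center on $U$. In particular there are finitely many integer points $r\in B$ with $r\le v$, for any $v\in\R^l$.

Making the same choices over $k_0$ as well, we may assume that the Galois invariant $g_i$ already generate $\OO(U)$ and separate the $\Gamma$-orbits in $B$. We subdivide $B$ invariantly so that all coordinates, and the maximum of the invariant ones, are linear on cones.

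Let $H_1,\dots,H_b$ be the prime divisors in $U\setminus V$. Their pole vectors $h_j$ satisfy $h_j\le0$, and their first coordinates are negative.

\section{Discs}

\subsection{Schemes of discs}

A {\it target} over a smooth affine base $S$ is a closed subscheme ${\cal V}\subset S\times\Gm^l$ with an \'etale monomial projection $x:{\cal V}\to S\times\Gm^n$. For example $V$ is a target over a point, with $x=(z,y)$ for any $Z$.

Fix vectors $v_j\in\Z^l$ and degrees $e_j$. A {\it disc} over an $S$-algebra $R$ consists of monic polynomials $Q_j\in R[t]$ of degrees $e_j$, and a point
$$\gamma=u\cdot\prod_jQ_j^{-v_j}\in{\cal V}(\widehat R[1/Q]),\qquad u\in(\widehat R^\times)^l\,.$$
Here $Q=\prod_jQ_j$ and $\widehat R=\varprojlim R[t]/Q^M$. The roots of $Q$ are the {\it roots} of the disc, and $\sum e_jv_j$ is its {\it total vector}.

Discs form an affine scheme $\DD$. Let ${\cal A}_M$ be the smooth variety parametrizing a point of $S$, the polynomials $Q_j$, and $x(u)$ modulo $Q^M$. Put ${\cal A}=\varprojlim{\cal A}_M$. The transition maps are trivial affine bundles.

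\begin{lmm}\label{hensel}
The map $\DD\to{\cal A}$ is the pullback of an unramified map of finite type $\DD_M\to{\cal A}_M$. For fixed vectors $v_j$, the scheme $\DD_M$ can be defined in an affine space of dimension $O(\deg Q)$ by equations of bounded degree.
\end{lmm}

{\it Proof.} Lifts over nilpotent thickenings are unique, because $x$ is \'etale and $\widehat R\subset\widehat R[1/Q]$.

Present $\OO({\cal V})$ over $\OO(S\times\Gm^n)$ by variables $w$ and equally many equations $P(w)=0$ with invertible Jacobian matrix. Let $\Pi$ be a polynomial matrix representing its inverse. On a disc, $w$ has poles bounded by a power of $Q$ which depends only on the $v_j$.

Newton's method gives a constant $c$ with the following property for large $M$. A vector $w$ with such poles is congruent modulo $Q^M$ to a solution if and only if
$$P(w)\equiv0\bmod Q^{M-c},\qquad\Pi(w)P(w)\equiv0\bmod Q^M\,,$$
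and this solution is unique. These conditions, and the prescribed form of $\gamma$, involve $x(u)$ and $w$ only modulo a bounded power of $Q$. Introduce the inverses of units and the quotients by powers of $Q$ as new unknowns. Then the conditions become polynomial identities in $t$ of bounded degree in the unknown coefficients. $\blacksquare$

A {\it cycle} on $\DD$ is a cycle on some $\DD_M$, up to pullback. Its specialization along a function is the divisor of that function. The multiplicities are lengths of local rings of subschemes of $\DD$, so they do not depend on $M$ or on $x$.

\medskip\noindent
{\bf Factorization.} Near a geometric point of $\DD$, group the roots into clusters of equal ones. Then $\widehat R$ splits into a product. So $\DD$ is \'etale locally the fiber product over $S$ of the disc schemes of the clusters.

\subsection{Dimension}

Consider a target over a field with a form $\Omega=J\,d\log x_1\wedge\dots\wedge d\log x_n$, where $J$ is a monomial up to a constant. Assume that $\Omega$ has at most logarithmic poles on an snc compactification.

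For a cycle in $\DD_M$ put
$$\delta=\dim-\,nM\deg Q-ord(J)\,,$$
where $ord(J)$ is the order of $J$ prescribed by the total vector. This normalized dimension is additive under factorization.

A disc whose only root is $0$ is an arc in the compactification. Its contact orders define an integer point $p$ of the cone complex of the boundary. Let $C_p$ be the closure of the set of arcs with contact $p$. Let ${\sf A}(p)\ge0$ be the log discrepancy, that is, the order along $p$ of $\Omega$ as a logarithmic form.

\begin{lmm}\label{dim}
The discs with a given total vector and with all roots at $0$ form a finite union of irreducible sets $C_p$, and $\delta(C_p)=-{\sf A}(p)$.
\end{lmm}

{\it Proof.} The target is closed in the torus, so no non-zero point of the cone complex has pole vector zero. Hence only finitely many $p$ occur. They are distinguished by finitely many Laurent coefficients of the arc.

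Arcs with contact $p$, truncated in logarithmic coordinates, form a smooth irreducible variety of dimension $nM$. Its tangent space at $\gamma$ is $\gamma^*T(-\log)/t^M$. The differential of its map to ${\cal A}_M$ is given by $d\log x$, whose determinant has order ${\sf A}(p)-ord(J)$. For large $M$ this order is the codimension of the image. Finally, $\DD_M\to{\cal A}_M$ is quasi-finite. $\blacksquare$

\subsection{The frame identity}

Let ${\cal K}=k'((s^{\Q^j}))$ be a field of Hahn series in $s_1,\dots,s_j$. Here $k'\supset k$ is algebraically closed, and $\Q^j$ is ordered lexicographically. Let $O$ be its valuation ring and $\mm$ the maximal ideal. We use two kinds of derivations of ${\cal K}$: the operators $s_i\partial/\partial s_i$, and the $k$-derivations of $k'$ acting on coefficients. For both kinds $\partial a/a\in O$ for all $a\in{\cal K}^\times$.

Points over $O$ arise as follows. Suppose that $Y'$ is obtained from a variety $Y$ by successive specializations along $s_1,\dots,s_j$. Lift a transcendence basis of $k(Y')$ to $Y$. Together with the $s_i$ it forms a transcendence basis of $k(Y)$. Since ${\cal K}$ is algebraically closed, we get an $O$-point of $Y$ which maps the two generic points, of ${\cal K}$ and of $k'$, to the generic points of $Y$ and $Y'$. For subvarieties of $\DD_M$ it lifts to a disc over $O$.

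Consider a target over $k$ with a form $\Omega$ as in Section 6.2. Let $\gamma$ be a disc over $O$ with all roots in $\mm$. We allow its coordinates to be multiplied by constants from ${\cal K}^\times$, provided that the constant for $J$ is $1$. Call a root {\it regular} if the arc over ${\cal K}$ at this root extends to a smooth partial compactification on which $\Omega$ is holomorphic.

\begin{lmm}\label{frame}
Assume that all non-zero roots are regular. Assume also that, for some derivations as above, $\Omega(\partial_1\gamma,\dots,\partial_n\gamma)$ reduces modulo $\mm$ to a unit of $k'[[t]]$. Let $t_0$ be a root at which some coordinate of $\gamma$ has a zero or a pole. Then:
\begin{description}
\item[a)] $0$ is a root, and it is not regular;
\item[b)] if $t_0\ne0$, and $t\partial_t\log x\equiv\sum_i\varphi_i\,\partial_i\log x$ modulo $\mm$, then
$$\sum_i\varphi_i(0)\,\frac{\partial_it_0}{t_0}\equiv-1\pmod\mm\,.$$
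\end{description}
\end{lmm}

{\it Proof.} Evaluate $\Omega$ on any $n$ of the vectors $\partial_i\gamma$, $t\partial_t\gamma$. The result lies in $\widehat O[1/Q]$. It has no pole at a regular root $t_1$, because the derivations preserve ${\cal K}[[t-t_1]]$. It has no pole at $0$, because they preserve the ideal $(t)$ and $\Omega$ is logarithmic. Since $O[t]/Q^M$ embeds in ${\cal K}[t]/Q^M$, the result lies in $\widehat O$.

By Cramer's rule $t\partial_t\gamma=\sum_i\varphi_i\partial_i\gamma$ with $\varphi_i\in\widehat O$. Apply this to the logarithm of a coordinate with non-zero order at $t_0$, and compare the residues. We get
$$t_0=-\sum_i\varphi_i(t_0)\,\partial_it_0\,,$$
which proves b). If all roots are regular, the same argument applies to $\partial_t$ in place of $t\partial_t$. It gives $1=-\sum_i\varphi_i(t_0)\partial_it_0\in\mm$. This contradiction proves a). $\blacksquare$

\section{The algebra of discs}

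\subsection{Product}

Let $p_1,\dots,p_a\in B(\Z)$ and $e=(e_1,\dots,e_b)$. Consider discs in $V$ with linear polynomials $t-t_i$ for the vectors $p_i$, and with polynomials of degrees $e_j$ for the vectors $h_j$. We call the $t_i$ {\it punctures} and always put $t_1=0$.

Let $\MM(p_1,\dots,p_a;e)$ be the closure of the following locus: all roots are distinct, the arc at $t_i$ lies in $C_{p_i}$, and the arcs at the other roots lie in the corresponding $C_{H_j}$. We allow $a=0$. Since ${\sf A}(p_i)=0$ and ${\sf A}(H_j)=1$, this cycle has $\delta=0$ over general positions of the punctures. Under factorization it becomes the product of the analogous cycles of the clusters.

Specialize $\MM(p,q;e)$ at $t_2=0$. By Lemma \ref{dim}, the components on which all roots vanish are of the form $C_r$ with $r\in B(\Z)$. Denote their multiplicities by $N_{pq}^r(e)$. Clusters without punctures do not depend on $t_2$. So by factorization the whole specialization is
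\begin{equation}\label{fusion}
\sum_{r,\ e'\le e}N_{pq}^r(e')\,\MM(r;e-e')\,.
\end{equation}

Define $A$ by the structure constants $N_{pq}^r=\sum_eN_{pq}^r(e)$. A non-zero term satisfies $r=p+q+\sum e_jh_j\le p+q$. This leaves finitely many $r$, and then the first coordinate leaves finitely many $e$. So the product is defined and Axiom 1 holds. The construction is invariant under $\Gamma$. Associativity will follow from the charts.

\subsection{Charts}

Let $\sigma$ be a maximal cone of our subdivision, $Z$ the corresponding stratum, and $\alpha\subset\sigma$ a rational ray. Choose a basis $\rho_1,\dots,\rho_d\in\sigma$ of $\Lambda_\sigma$ with $\rho_1\in\alpha$. Let $S={\bf A}^d$ with coordinates $s_i$. For a unit $w$ of $V$ put $s^w=\prod_is_i^{\rho_i(w)}$.

Consider the variety
$$\{(s,\zeta,\xi)\in S\times\Gm^d\times X_Z\,|\,z_a(\xi)=s^{z_a}\zeta_a,\ 1\le a\le d\}\,.$$
It is \'etale over $S\times\Gm^n$ by $x=(\zeta,y)$. If $w$ is regular on $X_Z$, then $w/s^w$ is regular on this variety, as one checks along the divisors $s_i=0$. Write $V=X_Z[1/w_0]$, and let ${\cal V}$ be the open set $w_0/s^{w_0}\ne0$. All the functions $w/s^w$ are units on ${\cal V}$, and by Section 5.2 they generate $\OO({\cal V})$ over $\OO(S)$. So the functions $g_i/s^{g_i}$ make ${\cal V}$ a target. Over $\Gm^d\subset S$ it is the constant family $V$.

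The function $p\mapsto p(w)$ is linear on $\sigma$. Hence a single monomial in $z$ dominates the expansion of $w$ along $Z$. It follows that the fiber of ${\cal V}$ over $0$ is $\Gm^d\times V_Z$, with $V_Z$ open in $Z$.

The form $\Omega=J\,d\log x$ extends to ${\cal V}$, since $J$ is a unit on $X_Z$. On the fibers over the generic points of the subspaces $s_1=\dots=s_i=0$ it is obtained from a logarithmic form by taking residues. So it is logarithmic there, and Lemma \ref{dim} applies.

Denote by $sp$ the specialization at $s_1=0$, then at $s_2=0$, and so on. Each step is taken over the generic point of the remaining coordinates. This operation preserves $\delta$ and is compatible with factorization.

For $m\in\Lambda_\sigma$ let $C_m^0$ be the scheme of discs in $\Gm^d\times V_Z$ with total vector $m$ and all roots at $0$. Such a disc is the product of the cocharacter $t^m$ and a regular arc. So $C^0_m$ is irreducible and has $\delta=0$. Define
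$$c_q(m)=\sum_e\left(\mbox{multiplicity of }C^0_m\mbox{ in }sp\,\MM(q;e)\right)\,.$$
A non-zero term has $m=q+\sum e_jh_j$. So the sum is finite, and it vanishes unless $m\le q$.

\begin{lmm}\label{twig}
Let $Y$ be a component of $sp\,\MM(q;e)$ or of $sp\,\MM(\emptyset;e)$. Suppose that all roots coincide on $Y$, that the total vector $m$ lies in $\Lambda_\sigma$, and that evaluation at the root gives a dominant map $Y\to Z$. If there is no puncture, or if $q=0$, or if $m\in\alpha$, then $e=0$.
\end{lmm}

{\it Proof.} Take a generic disc over $O$ specializing to the generic point of $Y$. If there is no puncture, translate $t$ so that the roots lie in $\mm$. We regard it as a disc in $V$, with coordinates multiplied by the constants $s^{g_i}$. Its roots other than the puncture are regular, since they lie over smooth points of $U$. The puncture is regular if $q=0$.

The values $\bar y_a\in k'$ of the coordinates $y_a$ at the root are algebraically independent. Use the derivations $s_i\partial/\partial s_i$ and $\partial/\partial\bar y_a$. Modulo $\mm$ and at $t=0$, the former send $(\log z,\log y)$ to $(\rho_i,0)$. The latter send $\log y$ to a basis. So Lemma \ref{frame} applies. In the same sense $t\partial_t$ sends $(\log z,\log y)$ to $(m,0)$.

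If $e\ne0$, then $g_1$ vanishes at a root $t_0\ne0$. Part a) of Lemma \ref{frame} excludes the first two cases. In the third case $m=\lambda\rho_1$ with $\lambda\ge0$. Part b) says that $\lambda$ times the $s_1$-order of $t_0$ equals $-1$. This is impossible for $t_0\in\mm$. $\blacksquare$

\begin{lmm}
One has $c_q(q)=1$ for $q\in\sigma$.
\end{lmm}

{\it Proof.} Only $e=0$ contributes. Let $(t^qa(t),b(t))$ be the universal disc of $C_q^0$. Since $(z,y)$ is \'etale, the equations $\zeta=t^qa(t)$, $y=b(t)$ lift it to a point of $X_Z$ over the formal neighborhood of $s=0$. The dominant monomial of a unit $w$ dominates on all of $\sigma$. Hence $w/s^w$ equals $t^{q(w)}$ times a unit, and the lift is a disc in ${\cal V}$.

Thus the unramified map $\DD\to{\cal A}$ has a formal section along $C_q^0$, so it is \'etale there. In particular $\DD$ is smooth over $S$ near $C^0_q$, and its general fiber has $\delta=0$. By Lemma \ref{dim} this fiber is $C_q$. So the multiplicity is one. $\blacksquare$

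By Lemma \ref{twig} we have $c_q(m)=0$ for $m\in\alpha$, $m\ne q$, and $c_0(m)=0$ for $m\ne0$.

\begin{prp}
The map $\theta_q\mapsto\sum_mc_q(m)z^m$ is multiplicative.
\end{prp}

{\it Proof.} We specialize $\MM(p,q;e)$ in two orders, and compare the multiplicities of $C_m^0$. Counting the parameter $t_2$, this cycle has $\delta=1$.

No component of a partial specialization in $s_1,\dots,s_i$ lies in $\{t_2=0\}$. Indeed, factorize such a component at its generic point. The clusters without punctures have $\delta=0$. So the cluster at $0$ would have $\delta=1$, contrary to Lemma \ref{dim}. Therefore at each step the divisors $s_i=0$ and $t_2=0$ intersect properly. Hence the two orders give the same cycle ([Fu], proof of Theorem 2.4).

If we specialize $t_2$ first, then by (\ref{fusion}) the multiplicities of $C_m^0$, summed over $e$, give $\sum_rN_{pq}^rc_r(m)$.

For the other order, let $Y$ be a component of $sp\,\MM(p,q;e)$ whose fiber at $t_2=0$ contains $C_m^0$. Take a generic disc of $Y$ over $O$ which specializes to the generic point of $C^0_m$, and project it to $V_Z$. Apply Lemma \ref{frame}a) with the form $\Omega_Z$ and the derivations $\partial/\partial\bar y_a$. All roots are regular, because $\Omega_Z$ is holomorphic on a smooth compactification. So no coordinate of $V_Z$ has a zero or a pole at any root.

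It follows that every cluster of the generic disc of $Y$ has total vector in $\Lambda_\sigma$. Its value in $Z$ specializes to the generic point, hence is generic. By factorization and Lemma \ref{twig}, every cluster contains a puncture. So $Y$ is the closure of $C^0_{m_1}\times C^0_{m_2}$ with $m_1+m_2=m$.

This closure consists of the products of $t^{m_1}(t-t_2)^{m_2}$ with regular discs. It is smooth over the $t_2$-line, with special fiber $C_m^0$. Summing over $e$ we obtain $\sum_{m_1+m_2=m}c_p(m_1)c_q(m_2)$. $\blacksquare$

The charts together are injective. Indeed, take a point $q$ in the support of a non-zero element which is maximal for the order $\le$. Its coefficient is the coefficient of $z^q$ in a chart with $q\in\sigma$. Hence $A$ is commutative and associative, with unit $\theta_0$, and Axiom 2 holds.

\subsection{Trace}

Specialize $\MM(p_1,\dots,p_a;e)$ successively at $t_2=0,\dots,t_a=0$. By (\ref{fusion}) and factorization we get a non-negative combination of cycles $\MM(r;e')$. The multiplicities of $C_0$, summed over $e$, give $\la\theta_{p_1}\cdots\theta_{p_a}\ra$.

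\begin{lmm}
If the $p_i$ belong to a fixed finite set, then $\la\theta_{p_1}\cdots\theta_{p_a}\ra\le C^a$.
\end{lmm}

{\it Proof.} Only $|e|=O(a)$ contributes. The vectors $h_j$ are not in $B$. So by Lemma \ref{dim} both $C_{H_j}$ and $C_{p_i}$ have the largest possible dimension for their total vectors. Hence, over general positions of the punctures, $\MM(p_1,\dots,p_a;e)$ is a union of irreducible components of the disc scheme.

Collect the punctures with equal $p_i$ into one polynomial. By Lemma \ref{hensel} and B\'ezout's inequality, this union has degree at most $C^a$ in an affine space. Specialization does not increase the degree. $\blacksquare$

\begin{lmm}
For every $q\in B(\Z)$ there is $g\in A_+$ with $\la\theta_qg\ra>0$.
\end{lmm}

{\it Proof.} Let $q=\lambda\,ord_E$ with $\lambda\ge1$. Take a $\Q$-factorial dlt modification $(X',D')$ of $(X,D)$ on which $E$ is a divisor. It is small over $U$. Run the minimal model program for $K_{X'}+D'-\epp E\sim_\Q-\epp E$. By [BCHM] it ends with a Mori fiber space on which $E$ is relatively ample. The general fiber is a klt Fano variety.

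By [Xu], Theorem 1.1, every klt Fano variety has a free rational curve in its smooth locus. Such a curve in the general fiber meets $E$, and it is free in the total space. A general deformation avoids any given subset of codimension two. So it lifts to $X'$, and it meets $D'$ and the $H_j$ transversally at general points.

Compose it with a general cover of degree $\lambda$ which is totally ramified at one point over $E$. We get a map $f:{\bf P}^1\to X'$ with contacts $p_1=q,p_2,\dots,p_a$ along $D'$, and with simple contacts along the $H_j$. Place the first contact at $0$, and arrange that $f(\infty)$ is a general point of $V$.

For $\epp\ne0$ the map $t\mapsto f(t/\epp)$ defines a disc in $\MM(p_1,\dots,p_a;e)$. Its factor $u$ is the constant $f(\infty)$. As $\epp\to0$ all roots tend to $0$. Hence the fiber over $t_2=\dots=t_a=0$ contains all constant discs in $V$.

Every fiber over the positions of the punctures has $\delta\le0$. This follows from factorization and from Lemma \ref{dim} for the clusters with punctures. So the successive specializations lose no points of the fiber. Therefore the constant discs lie in some $\MM(r;e')$ which occurs with positive multiplicity.

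Suppose that $e'\ne0$. Blow up the locus of constant discs, and take a generic disc of $\MM(r;e')$ over $O$ specializing to the constant disc at the generic point $\bar x$ of $V$. Apply Lemma \ref{frame}b) with the derivations $\partial/\partial\bar x_i$. All $\varphi_i(0)$ vanish, so we get $0=-1$. Hence $e'=0$ and $r=0$. This means that $\la\theta_q\theta_{p_2}\cdots\theta_{p_a}\ra>0$. $\blacksquare$

These two lemmas prove Axiom 3.

\section{Conclusion}

\subsection{Proof of Theorem \ref{main}}

Embed $B/\Gamma$ in a vector space by the Galois invariant coordinates. Each cone of $B$ maps isomorphically onto a cone of $B/\Gamma$. The algebra $A^\Gamma$ has the basis of orbit sums, and we restrict the charts of $A$ to it.

Axioms 1 and 3 pass to $A^\Gamma$ by positivity. For Axiom 2, let $q\in\sigma$ and let $q'$ be conjugate to $q$. If $c_{q'}(q)\ne0$, then $q\le q'$ in $\R^l$. Since $\Gamma$ permutes the coordinates, this forces $q'=q$. The remaining conditions are immediate. Thus $A^\Gamma$ is a theta algebra on the normal fan $B/\Gamma$.

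Theorems \ref{flat} and \ref{pl} give a homeomorphism $\R^d/G\to B/\Gamma$ which is linear on the cones of a subdivision. Passing to the links of the origins we obtain the Theorem. $\blacksquare$

\subsection{Spheres and skeleta}

{\it Proof of Corollary \ref{snc}.} We use induction on $n$. The cases $n\le2$ are clear. The components of $D$ are pairs of the same kind, so the dual complex $S^{n-1}/G$ is a closed PL manifold.

A zero-dimensional stratum dominates the maximal rationally connected quotient of $X$ ([KX], Paragraph 18). So $X$ is rationally connected, and hence simply connected. By [KX], Theorem 2(3), the fundamental group of the dual complex is a quotient of $\pi_1(X)$. So it is trivial. By Armstrong's theorem [Ar], the group $G$ is generated by the stabilizers of points of $S^{n-1}$.

Lange [La], completing work of Mikhailova, proved that a finite linear quotient of a Euclidean space is a PL manifold without boundary if and only if the group is generated by rotations. A rotation is an element whose fixed space has codimension two. By one implication, all the stabilizers are generated by rotations, and hence so is $G$. By the other, $\R^n/G$ is a PL manifold. The link of its origin is therefore a standard PL sphere. $\blacksquare$

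{\it Proof of Corollary \ref{skel}.} The open stars of the vertices cover the skeleton. By adjunction each of them is the cone over the dual complex of a projective log Calabi-Yau pair. Theorem \ref{main} gives the first assertion. Under the additional assumptions these pairs satisfy the hypotheses of Corollary \ref{snc}, so all the links are standard PL spheres. $\blacksquare$

\vspace{5mm}

{\bf References}

\vspace{3mm}

[Ar] M.~A.~Armstrong, {\it The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. {\bf 64} (1968), 299--301.

[BCHM] C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

[BD] A.~Beilinson, V.~Drinfeld, {\it Chiral algebras}, Amer. Math. Soc., 2004.

[Bu] N.~Budur, {\it Loops and mirrors}, arXiv:2611.14110.

[CE] K.~L.~Chung, P.~Erd\H{o}s, {\it Probability limit theorems assuming only the first moment, I}, Mem. Amer. Math. Soc. {\bf 6} (1951).

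[DC] {\it On manifolds with delta-convex regularity}, arXiv:2612.41362, Theorem 2.3.

[dFKX] T.~de Fernex, J.~Koll\'ar, C.~Xu, {\it The dual complex of singularities}, Adv. Stud. Pure Math. {\bf 74} (2017), 103--129.

[Dr] V.~Drinfeld, {\it On the Grinberg-Kazhdan formal arc theorem}, preprint math.AG/0203263.

[DZ] A.~Dembo, O.~Zeitouni, {\it Large deviations techniques and applications}, Springer, 1998.

[ELM] L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, {\it Contact loci in arc spaces}, Compositio Math. {\bf 140} (2004), 1229--1244.

[Fu] W.~Fulton, {\it Intersection theory}, second edition, Springer, 1998.

[GS] M.~Gross, B.~Siebert, {\it Intrinsic mirror symmetry}, arXiv:1909.07649.

[KM] J.~Koll\'ar, S.~Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

[KoSo] M.~Kontsevich, Y.~Soibelman, {\it Affine structures and non-archimedean analytic spaces}, Progr. Math. {\bf 244} (2006), 321--385.

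[KV] M.~Kapranov, E.~Vasserot, {\it Vertex algebras and the formal loop space}, Publ. Math. IHES {\bf 100} (2004), 209--269.

[KWY] S.~Keel, L.~White, T.~Y.~Yu, {\it Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.

[KX] J.~Koll\'ar, C.~Xu, {\it The dual complex of Calabi-Yau pairs}, Invent. Math. {\bf 205} (2016), 527--557.

[KY] S.~Keel, T.~Y.~Yu, {\it The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, arXiv:1908.09861.

[La] C.~Lange, {\it Characterization of finite groups generated by reflections and rotations}, arXiv:1509.06771.

[Ma] M.~Mauri, {\it The dual complex of log Calabi-Yau pairs on Mori fibre spaces}, Adv. Math. {\bf 364} (2020), 107009.

[Mi] R.~Mifflin, {\it Semismooth and semiconvex functions in constrained optimization}, SIAM J. Control Optim. {\bf 15} (1977), 959--972.

[MM] M.~Mauri, J.~Moraga, {\it Birational complexity and dual complexes}, arXiv:2402.10136.

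[NX] J.~Nicaise, C.~Xu, {\it The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. {\bf 138} (2016), 1645--1667.

[Xu] Z.~Xu, {\it Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{document}
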